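\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage{parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Min}{\operatorname{Min}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\Conv}{\operatorname{Conv}}

\title{Geodesic Homotopies and the Dimension Gap in Higher Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a simple Lie group of real rank $r\ge2$ whose symmetric space has dimension $n$. Let $\Lambda$ be a discrete subgroup of infinite covolume whose nontrivial elements have positive translation length. We prove the bound
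\[
\cd\Lambda\le n-r
\]
on its cohomological dimension. Equality occurs in $\mathrm{SL}_l(\mathbb R)$ and $\mathrm{SO}(p,q)$. We also prove cosystolic expansion below the rank, with arbitrary abelian coefficients, for compact locally symmetric spaces of bounded geometry and for quotients of Bruhat--Tits buildings, with no restriction on the residue field. The proofs use an operator identity resembling the one behind the zeta identity of Kang and Wang: we construct an integral cochain homotopy from the identity to a sum of geodesic successor moves. Spectral estimates are used only to choose the directions of these moves.
\end{abstract}

\section{Introduction}

Let $X$ be an $n$-dimensional symmetric space of noncompact type. A torsion-free discrete group $\Lambda$ of isometries of $X$ has cohomological dimension at most $n$, with equality exactly when it is cocompact. In real hyperbolic space every smaller value occurs. When $X$ is irreducible of rank $r\ge2$, one expects a gap below $n$. Totally geodesic subspaces show that a general gap cannot exceed $r$, and the problem is whether the full rank is attained.

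Kapovich \cite{Ka} bounded the homological dimension of Kleinian groups in terms of the critical exponent. Connell, McReynolds and Wang \cite{CMW23,CMW25} extended this approach by means of a contracting flow, and Fr\k{a}czyk and Lowe \cite{FL24,FL26} developed a method based on minimal submanifolds. In higher rank these methods give vanishing of homology, under a lower bound on the injectivity radius, in a range of codimensions that is a fraction of the rank. For $\mathrm{SL}_l(\mathbb R)$ the range is about $l/8$, while the rank is $l-1$. The full range below the rank is known for a different question: Bader, Bader, Bader and Sauer \cite{BBBS} recently proved vanishing of cohomology with $L^p$ coefficients; see also the survey \cite{BS}. That theorem produces real $p$-summable primitives. The dimension problem requires control of supports, with coefficients in any module.

A related direction is high-dimensional expansion, as proposed by Gromov \cite{Gr}. Kaufman, Kazhdan and Lubotzky \cite{KKL} and Evra and Kaufman \cite{EK} obtained cosystolic expanders as skeleta of finite quotients of affine buildings. Other coefficients are treated in \cite{DD,GT}. These arguments rest on strong expansion of links. They therefore require a large residue field, and they do not apply to symmetric spaces.

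This paper treats both questions with a homotopy that has an analogue in the theory of zeta functions of complexes. For a complex of type $\widetilde A_2$, Kang and Wang \cite{KW}, building on \cite{KL,KY}, consider the cochain map
\[
(1-u^3)\Id+d\delta+\delta d .
\]
Their operator $\delta$ comes from the incidence structure of spherical links, and the components of this map in positive degree factor through the operators that advance a face along a geodesic. Two features matter here: a scalar is homotopic to an expression in geodesic successor operators, and the homotopy is defined over the integers.

We construct a homotopy with these two features in every rank, for symmetric spaces and buildings alike. The spherical building at infinity takes the place of the links. Given a chamber at infinity for each vertex and an integer $T\ge1$, we obtain
\[
\Phi_T=\Id-d\delta_T-\delta_Td\qquad\text{in degrees at most }r-1 .
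\]
The value of $\Phi_T\alpha$ on a face depends only on the values of $\alpha$ near $O(T^{r-1})$ points, each reached by at least $T$ successor steps. If the chambers are random, these points equidistribute exponentially fast in $T$. A suitable choice therefore halves the support of any sparse cocycle, whatever the coefficients are.

Our main theorem is the bound
\[
\cd\Lambda\le n-r
\]
for every discrete $\Lambda$ of infinite covolume whose nontrivial elements have positive translation length (Theorem~\ref{thm:gap}). It applies whenever $\Lambda\backslash X$ has positive injectivity radius, and in particular to all subgroups of infinite index in torsion-free cocompact lattices. However, the injectivity radius is allowed to be zero. Cusp groups show that some hypothesis is necessary; without any, we prove that cohomology above degree $n-r$ is detected on the thin part. The second result (Theorem~\ref{thm:small}) states that a sparse cocycle of degree at most $r-1$ has a primitive of proportional size. It gives cosystolic expansion for simple groups of higher rank over every local field.

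Several ideas are borrowed. The cone operators on a spherical building are those of Gromov \cite{Gr} and of Lubotzky, Meshulam and Mozes \cite{LMM}. Leuzinger and Young \cite{LY} used random flats and equidistribution to build fillings that avoid the cusps of a lattice. The spectral input is the uniform decay of matrix coefficients \cite{Co,Oh}, and the final choice of chambers is made by the method of conditional expectations.

Section~\ref{s:geometry} sets up the geometry at infinity, and Section~\ref{s:successor} introduces the successor operators. Section~\ref{s:fronts} estimates where the successor moves end and states the main theorems. The proofs occupy Section~\ref{s:proof}. Section~\ref{s:examples} tests the bounds on examples.

\section{Geometry at Infinity}\label{s:geometry}

Throughout, $G$ and $X$ are as in one of the following cases.
\begin{itemize}
\item[(R)] $G$ is a connected simple real Lie group with finite center, and $X$ is its symmetric space.
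\item[(N)] $\mathbf G$ is a connected absolutely almost simple group over a non-Archimedean local field $F$, $X$ is its Bruhat--Tits building, and $G$ is the type-preserving subgroup of $\mathbf G(F)$.
\end{itemize}
The rank $r$ is the dimension of a maximal flat in $X$, and we assume $r\ge2$. The letter $\Lambda$ denotes a torsion-free discrete subgroup of $G$. It acts freely on $X$, and we put $M=\Lambda\backslash X$. We write $\mathbb N=\{0,1,2,\dots\}$.

\subsection{The spherical building}

We use the following standard facts \cite{AB,BH,Ti}. The space $X$ is proper and $\mathrm{CAT}(0)$, and $G$ acts on it properly and cocompactly. Fix $o\in X$, a special vertex in case (N). Let $K$ be its stabilizer and let $V=Go$, with a $G$-invariant measure $\vol$. In case (R), $V=X$.

The boundary of $X$ is a spherical building $\Delta$ of dimension $r-1$, on which $G$ acts strongly transitively and preserving types. The type of a simplex $\tau$ is a subset $J(\tau)$ of $\{1,\dots,r\}$, and we orient $\tau$ by the order of the types. The group $K$ is transitive on the compact space $\Omega$ of chambers. For $x\in V$, let $\nu_x$ be the probability measure on $\Omega$ invariant under the stabilizer of $x$. These measures have continuous Radon--Nikodym derivatives, so for each $D$ there is $C_D$ with
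\begin{equation}\label{eq:harnack}
\nu_y\le C_D\,\nu_x\qquad\text{whenever }d(x,y)\le D .
\end{equation}

Let $C_*(\Delta)$ be the augmented integral chain complex, so that $C_{-1}(\Delta)$ is generated by the empty simplex $\emptyset$.

\begin{lemma}[Chains spanned by chambers]\label{lem:theta}
Put $\theta_{-1}=\emptyset$. For $0\le k\le r-1$ there are $G$-equivariant Borel maps $\theta_k:\Omega^{k+1}\to C_k(\Delta)$ such that
\[
\partial\theta_k(c_0,\dots,c_k)=\sum_{i=0}^k(-1)^i\theta_{k-1}(c_0,\dots,\widehat{c_i},\dots,c_k).
\]
The number of simplices in $\theta_k(c_0,\dots,c_k)$ is bounded in terms of $G$.
\end{lemma}

\begin{proof}
For a chamber $c$ and a simplex $\tau$, let $\Conv(c,\tau)$ be the intersection of all apartments containing both. It is a convex chamber subcomplex of an apartment. Thus it is either a sphere of dimension $r-1$, or an intersection of half-apartments containing $c$, in which case it is contractible. Its reduced homology vanishes in degrees at most $r-2$.

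An element of $G$ fixing $c$ and $\tau$ preserves $\Conv(c,\tau)$. It fixes this complex pointwise, because a simplex of an apartment through $c$ is determined by its type and its position relative to $c$.

We construct chains $\kappa_c(\tau)$ in $\Conv(c,\tau)$, for $\dim\tau\le r-2$, such that
\[
\partial\kappa_c+\kappa_c\partial=\Id,\qquad \kappa_{gc}(g\tau)=g\,\kappa_c(\tau).
\]
Let $\kappa_c(\emptyset)$ be the vertex of $c$ of type $1$. Inductively, $\tau-\kappa_c(\partial\tau)$ is a reduced cycle in $\Conv(c,\tau)$, and hence bounds there. Choose a filling for one pair $(c,\tau)$ in each $G$-orbit and extend equivariantly. The extension is well defined by the preceding paragraph.

The Bruhat decomposition shows that there are finitely many orbits, so these chains have bounded size. Each orbit is the injective continuous image of a $\sigma$-compact homogeneous space, so $\kappa_c(\tau)$ is a Borel function of $(c,\tau)$. Finally, the right-hand side of the formula in the lemma is a cycle by induction, and we define $\theta_k(c_0,\dots,c_k)$ by applying $\kappa_{c_0}$ to it.
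\end{proof}

\subsection{Bounded complexes}

\begin{definition}[Bounded complex]\label{def:bounded}
A \emph{$b$-bounded complex} is a simplicial complex $\widetilde Y$ with an action of $\Lambda$ and an equivariant map $v\mapsto x_v$ from its vertices to $V$, such that:
\begin{enumerate}
\item distinct vertices of a simplex lie in distinct $\Lambda$-orbits;
\item $d(x_v,x_w)\le b$ whenever $v$ and $w$ are adjacent;
\item each closed unit ball of $X$ contains $x_v$ for at most $b$ vertices $v$.
\end{enumerate}
\end{definition}

An \emph{ordered $k$-face} is a tuple $\sigma=(v_0,\dots,v_k)$ whose entries span a simplex; repetitions are allowed. Put $x_\sigma=x_{v_0}$. Let $\Sigma$ be the set of $\Lambda$-orbits of ordered faces with $0\le k\le r-1$. Each orbit of vertices occurs in a bounded number of elements of $\Sigma$.

From now on, $C$ and $c$ in estimates denote positive constants depending only on $G$ and $b$. Their values may change from line to line. Unfolding and condition (3) give, for every Borel function $\psi\ge0$ on $\Lambda\backslash V$,
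\begin{equation}\label{eq:unfold}
\sum_{\sigma\in\Sigma}\ \int_{\{y\in V:\ d(x_\sigma,y)\le1\}}\psi\ \le\ C\int_{\Lambda\backslash V}\psi .
\end{equation}
In particular, $|\Sigma|\le C\vol(\Lambda\backslash V)$.

\begin{definition}[Bounded triangulation]
A \emph{$b$-bounded triangulation} of $M$ is the quotient $Y$ of a $\Lambda$-invariant triangulation $\widetilde Y$ of $X$ that satisfies (1), has simplices of diameter at most $b$, and has at most $b$ simplices meeting any unit ball.
\end{definition}

Such a triangulation becomes a bounded complex, with a constant depending on $G$ and $b$, when $x_v$ is chosen equivariantly as a point of $V$ nearest to $v$. We write $|Y|\le\infty$ for the number of simplices of $Y$. For a $\mathbb Z\Lambda$-module $A$, put
\[
C^k(Y;A)=\operatorname{Hom}_\Lambda(C_k(\widetilde Y),A)\quad(k\ge0),\qquad C^{-1}(Y;A)=0 .
\]
The \emph{size} $|\alpha|$ of a cochain is the number of simplices of $Y$ on which it is nonzero.

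\begin{example}
In case (N), the simplicial structure of the building is a bounded triangulation for every $\Lambda$, with $b$ depending only on $G$. In case (R), if $M$ has injectivity radius at least $\eta>0$, it has a bounded triangulation with $b$ depending only on $G$ and $\eta$; see \cite{Bow}.
\end{example}

\section{Successor Operators}\label{s:successor}

\subsection{Successor maps}

Fix a maximal flat through $o$ and a chamber $c_*$ in its boundary, with vertices $\xi_1,\dots,\xi_r$. In the corresponding maximal split torus choose $a_j$ translating the flat towards $\xi_j$, by a distance $\ell_j>0$. In case (N) we take $a_j$ from the simply connected cover of $\mathbf G$. For $m\in\mathbb N^r$ put $a^m=\prod_j a_j^{m_j}$ and $|m|=\max_j m_j$. We regard $\mathbb N^J$ as a subset of $\mathbb N^r$.

\begin{definition}[Successor]
Let $\xi$ be a vertex of $\Delta$ of type $j$. The \emph{successor} $s_\xi(x)$ of $x\in V$ is the point at distance $\ell_j$ from $x$ on the ray from $x$ to $\xi$.
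\end{definition}

The group $G$ is transitive on $V\times\Omega$, and $s_{g\xi_j}(ga^mo)=ga_ja^mo$. Hence the successor maps preserve $V$, and those belonging to the vertices of one simplex commute. For $m\in\mathbb N^{J(\tau)}$, let $s_\tau^m$ be the composite in which the vertex of $\tau$ of type $j$ is used $m_j$ times. The distance between two asymptotic rays is convex and bounded, hence nonincreasing. Therefore
\begin{equation}\label{eq:lip}
d(s_\tau^mx,s_\tau^my)\le d(x,y).
\end{equation}

\begin{example}[The case of $\mathrm{PGL}_3$]
A ray from a vertex of the building to a vertex of $\Delta$ is an edge geodesic in the sense of \cite{KW}. One may choose $a_j$ so that $s_\xi$ consists of three edge successor steps, the least number that restores the color.
\end{example}

\subsection{The averaging operators}

For a function $f$ on $\Lambda\backslash V$ and $m\in\mathbb N^r$, define
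\[
(A_mf)(x)=\int_\Omega f(s_\tau^mx)\,d\nu_x(\tau).
\]

\begin{proposition}\label{prop:decay}
For $f\in L^1\cap L^2(\Lambda\backslash V)$,
\[
\|A_mf\|_2\le Ce^{-c|m|}\|f\|_2+\vol(\Lambda\backslash V)^{-1/2}\|f\|_1 .
\]
The constants depend only on $G$, and the last term is zero if the volume is infinite.
\end{proposition}

\begin{proof}
Let $\pi$ be the representation on $L^2(\Lambda\backslash G)$, and let $e_K$ be the projection onto the $K$-fixed vectors. Then $A_m=e_K\pi(a^m)e_K$. The last term accounts for the constant component of $f$, so we may assume that $f$ is orthogonal to the invariant vectors.

In case (R) we use the uniform decay theorem \cite{Co,Oh}. Since $r\ge2$, it provides $C,c>0$ such that
\[
|\langle\pi'(g)v,w\rangle|\le Ce^{-c\,d(o,go)}\|v\|\,\|w\|
\]
for all $K$-fixed vectors $v,w$ in any unitary representation $\pi'$ without invariant vectors. As $d(o,a^mo)\ge c|m|$, the result follows.

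In case (N) we recall an argument that works in every characteristic. Let $G_1$ be the group of $F$-points of the simply connected cover. Its image is normal in $G$ and transitive on $V$. The projection of $f$ to the $G_1$-invariant vectors is thus $G$-invariant, and so it is zero. Let $I$ be an Iwahori subgroup of $G_1$ fixing an alcove at $o$ in the chosen flat. Lengths of dominant translations add, so $Ia^mIa^{m'}I=Ia^{m+m'}I$. In any unitary representation $\pi'$ of $G_1$, the operators $L_j=e_I\pi'(a_j)e_I$ are therefore commuting contractions, and
\[
e_I\pi'(a^m)e_I=\prod_jL_j^{m_j}.
\]
It suffices to find, for each $j$, an integer $t$ with $\|L_j^t\|\le1/2$ in every representation without invariant vectors.

If there were none, $L_j$ would have spectral radius $1$ in a direct sum of such representations. We would get $I$-fixed unit vectors $v_i$ with $\langle\pi'(a_j)v_i,v_i\rangle\to z$ and $|z|=1$. A subsequence of the $I$-bi-invariant functions $\langle\pi'(\cdot)v_i,v_i\rangle$ converges uniformly on compact sets. The limit is the coefficient of a unit eigenvector of $a_j$ in some unitary representation. Coefficients of representations of $G_1$ without invariant vectors vanish at infinity \cite{HM}, so this eigenvector is invariant. The $v_i$ are then almost invariant, which contradicts property (T) of $G_1$ \cite[Theorem 1.6.1]{BHV}.
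\end{proof}

\section{Geodesic Fronts}\label{s:fronts}

In this section we attach to each face a finite family of distant points, and show that these families can be steered away from a small set. We then state the main theorems.

\subsection{Direction fields and fronts}

Let $\widetilde Y$ be a $b$-bounded complex. A \emph{direction field} is an equivariant map $\omega$ from its vertices to $\Omega$. For an ordered face $\sigma=(v_0,\dots,v_k)$ with $k\le r-1$, put
\[
\theta(\sigma)=\theta_k(\omega(v_0),\dots,\omega(v_k)).
\]
Let $\Theta(\sigma)$ be the set of simplices occurring in $\theta(v_0,\dots,v_i)$ for some $0\le i\le k$. It has at most $C$ elements.

\begin{definition}[Front]
For an integer $t\ge1$, the \emph{front of $\sigma$ at time $t$} is the family of points
\[
s_\tau^m(x_\sigma),\qquad \tau\in\Theta(\sigma),\quad m\in\mathbb N^{J(\tau)},\quad |m|=t .
\]
For a compact set $U\subset\Lambda\backslash V$, let $N_t^U(\sigma)$ be the number of pairs $(\tau,m)$ for which this point projects into $U$.
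\end{definition}

The number $N_t^U(\sigma)$ depends only on the orbit of $\sigma$. To obtain a random direction field, choose $\omega(v)$ with law $\nu_{x_v}$ for one vertex $v$ in each orbit, independently, and extend equivariantly.

\begin{proposition}\label{prop:front}
Let $U^+$ be the closed $1$-neighborhood of $U$ in $\Lambda\backslash V$. Then
\[
\Bigl(\sum_{\sigma\in\Sigma}\bigl(\mathbb E\,N_t^U(\sigma)\bigr)^2\Bigr)^{1/2}
\le Ct^{r-1}\Bigl(e^{-ct}\vol(U^+)^{1/2}+\frac{\vol(U^+)}{\vol(\Lambda\backslash V)^{1/2}}\Bigr).
\]
\end{proposition}

\begin{proof}
Fix $\sigma$ and put $x=x_\sigma$. By condition (1) of Definition~\ref{def:bounded}, the chambers at its distinct vertices are independent. By \eqref{eq:harnack}, we may replace the law of each by $\nu_x$ at the cost of a factor $C$.

After this replacement the law of $\Theta(\sigma)$ is invariant under the stabilizer of $x$, since the maps $\theta_k$ are equivariant. The stabilizer is transitive on the simplices of each type. On the simplices of a given type, the expected counting measure of $\Theta(\sigma)$ is therefore a bounded multiple of the image of $\nu_x$. Hence
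\[
\mathbb E\,N_t^U(\sigma)\le C\sum_{|m|=t}(A_m1_U)(x_\sigma).
\]

If $y\in V$ and $d(x_\sigma,y)\le1$, then \eqref{eq:harnack} and \eqref{eq:lip} give
$(A_m1_U)(x_\sigma)\le C(A_m1_{U^+})(y)$. Squaring, integrating over $y$ and applying \eqref{eq:unfold}, we obtain
\[
\sum_{\sigma\in\Sigma}(A_m1_U)(x_\sigma)^2\le C\,\|A_m1_{U^+}\|_2^2 .
\]
There are at most $Ct^{r-1}$ indices with $|m|=t$. The triangle inequality and Proposition~\ref{prop:decay} complete the proof.
\end{proof}

\subsection{Choice of a direction field}

We cannot average cochains with values in a general module. The next lemma replaces the average by a single choice.

\begin{lemma}[Simultaneous selection]\label{lem:select}
There is $C_0=C_0(G,b)$ with the following property. For each $\sigma\in\Sigma$, let $Z_\sigma\ge0$ be an integrable Borel function of the chambers at the vertices of $\sigma$. Then some direction field satisfies
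\[
Z_\sigma\le C_0\,\mathbb E Z_\sigma\qquad\text{for all }\sigma\in\Sigma .
\]
\end{lemma}

\begin{proof}
There are countably many independent chambers. Each affects at most $D=D(G,b)$ of the functions, and each function depends on at most $r$ chambers. Fix the chambers one at a time, and keep track of the integral of each $Z_\sigma$ over the chambers not yet fixed.

By Markov's inequality, the next chamber multiplies a given one of these integrals by more than $2D$ with probability at most $1/(2D)$. It can therefore be chosen so that this happens for none of the functions it affects. Each integral changes at most $r$ times, so $C_0=(2D)^r$ works.
\end{proof}

\begin{lemma}[Proper direction fields]\label{lem:proper}
If $\vol(\Lambda\backslash V)=\infty$, there is a direction field such that
\[
\sum_{\sigma\in\Sigma}\sum_{t\ge1}N_t^U(\sigma)<\infty
\qquad\text{for every compact }U .
\]
\end{lemma}

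\begin{proof}
Choose compact sets $\emptyset=U_0\subset U_1\subset\cdots$ such that every compact set lies in one of them. Put $W_i(\sigma)=\sum_tN_t^{U_i}(\sigma)$. Summing Proposition~\ref{prop:front} over $t$ shows that $\mathbb EW_i\in\ell^2(\Sigma)$ for each $i$.

Enumerate $\Sigma$ as $\sigma_1,\sigma_2,\dots$, and let $i(p)$ be the largest $i\le p$ with $C_0\,\mathbb EW_i(\sigma_p)<1$. For each $i$ we have $i(p)\ge i$ for all but finitely many $p$. Define
\[
Z_{\sigma_p}=W_{i(p)}(\sigma_p)+\mathbf 1\{W_i(\sigma_p)=\infty\text{ for some }i\}.
\]
The second term has expectation zero. Lemma~\ref{lem:select} gives a direction field for which every $Z_\sigma$ is less than $1$, and hence is zero. For this field, $W_i(\sigma_p)$ is always finite, and it vanishes once $i(p)\ge i$.
\end{proof}

\subsection{Statement of the main theorems}

The \emph{translation length} of $g\in G$ is $\inf_xd(x,gx)$. Let $X_{<\varepsilon}$ be the set of points moved less than $\varepsilon$ by some nontrivial element of $\Lambda$. Its quotient $M_{<\varepsilon}$ is the \emph{thin part} of $M$.

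\begin{theorem}[Dimension gap]\label{thm:gap}
In case \textup{(R)}, let $n=\dim X$ and suppose that $\Lambda$ has infinite covolume.
\begin{enumerate}
\item For every $\varepsilon>0$, every $\mathbb Z\Lambda$-module $A$ and every $j>n-r$, the restriction map $H^j(M;A)\to H^j(M_{<\varepsilon};A)$ is injective.
\item If every nontrivial element of $\Lambda$ has positive translation length, then $\cd\Lambda\le n-r$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Sparse cocycles]\label{thm:small}
In cases \textup{(R)} and \textup{(N)} there are $\varepsilon,C>0$, depending only on $G$ and $b$, with the following property. Let $Y$ be a $b$-bounded triangulation of $M$, let $A$ be a $\mathbb Z\Lambda$-module, and let $0\le k\le r-1$. Every finitely supported cocycle $\alpha\in C^k(Y;A)$ with $|\alpha|\le\varepsilon|Y|$ satisfies
\[
\alpha=d\beta,\qquad |\beta|\le C|\alpha|,
\]
for some $\beta\in C^{k-1}(Y;A)$. Consequently:
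\begin{enumerate}
\item if $Y$ is infinite, then $H_c^k(Y;A)=0$ for $k\le r-1$;
\item if $Y$ is finite, every cocycle of degree at most $r-1$ that is not a coboundary has size greater than $\varepsilon|Y|$, and every cochain $\gamma$ of degree at most $r-2$ differs from a cocycle on at most $C|d\gamma|$ simplices.
\end{enumerate}
\end{theorem}

\begin{remark}[Comparison with the case of large residue field]
Statement (2) says that the $(r-1)$-skeleta of the finite complexes $Y$ form a family of cosystolic expanders. This is the range of degrees obtained in \cite{EK,GT} for buildings with sufficiently large residue field. We do not prove the expansion inequality for cochains $\gamma$ of degree $r-1$.
\end{remark}

\section{The Geodesic Homotopy and the Proofs of the Main Theorems}\label{s:proof}

We first construct the homotopy on an arbitrary bounded complex. We then apply it to a triangulation, and afterwards to a net in the thick part of $M$.

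\subsection{The homotopy identity}

Fix a $b$-bounded complex $\widetilde Y$ and a direction field. Let $O_k$ be the free abelian group on the ordered $k$-faces, and let $R_k$ be the free abelian group on $V^{k+1}$. Both carry the usual alternating boundary, in degrees $k\ge0$. Let
\[
\iota:O_*\to R_*,\qquad \iota(v_0,\dots,v_k)=(x_{v_0},\dots,x_{v_k}),
\]
and put $D_0=b+\ell_1+\dots+\ell_r$.

\begin{proposition}\label{prop:homotopy}
For $T\ge1$ and $k\le r-1$ there are $\Lambda$-equivariant homomorphisms $H_T:O_k\to R_{k+1}$ and $\Psi_T:O_k\to R_k$ with
\begin{equation}\label{eq:homotopy}
\boxed{\partial H_T+H_T\partial=\iota-\Psi_T .}
\end{equation}
With $H_0=0$, each tuple occurring in $\Psi_T\sigma$ or in $(H_T-H_{T-1})\sigma$ lies in the ball of radius $D_0$ about a point of the front of $\sigma$ at time $T$.
\end{proposition}

\begin{proof}
For each simplex $\tau$ of $\Delta$ take the orthant $[0,\infty)^{J(\tau)}$, divided into unit cubes. Identify the orthant of each face of $\tau$ with the corresponding coordinate suborthant. The result is a cube complex $Q$ with an action of $G$ and an apex $\mathbf 0$. Its vertices are represented by pairs $(\tau,m)$, and the map $s_\tau^m$ depends only on the vertex.

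Let $q$ be a cube of $Q$ and let $\mathbf x=(x_0,\dots,x_k)\in V^{k+1}$. Triangulate the product of $q$ with the standard $k$-simplex by the Eilenberg--Zilber shuffle triangulation, ordering the factors of $q$ by type and placing the simplex last. Send the vertex $((\tau,m),i)$ to $s_\tau^m(x_i)$. The shuffle map is a chain map and is compatible with faces, so this defines an equivariant chain map
\[
E:C_*(Q)\otimes R_*\longrightarrow R_*,\qquad E(\mathbf 0\otimes\mathbf x)=\mathbf x .
\]

For a nonempty simplex $\tau$, let $B_T\tau$ be the cubical chain $[0,T]^{J(\tau)}$. Let $F_T\tau$ be the part of its boundary on which some coordinate equals $T$. The remaining faces are the boxes belonging to the facets of $\tau$. Thus
\[
\partial B_T\tau=
\begin{cases}
F_T\tau-\mathbf 0,&\dim\tau=0,\\
F_T\tau-B_T\partial\tau,&\dim\tau>0 .
\end{cases}
\]
Let $e:O_*\to C_*(Q)$ send each vertex to $\mathbf 0$ and vanish in positive degree. By Lemma~\ref{lem:theta}, $\theta$ is a chain map preserving the augmentation. In degrees at most $r-1$ we therefore have
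\begin{equation}\label{eq:box}
\partial(B_T\theta)+(B_T\theta)\partial=F_T\theta-e .
\end{equation}

Let $\mathrm{AW}(v_0,\dots,v_k)=\sum_i(v_0,\dots,v_i)\otimes(v_i,\dots,v_k)$ be the Alexander--Whitney chain map, and define
\[
H_T=-E\circ(B_T\theta\otimes\iota)\circ\mathrm{AW},\qquad
\Psi_T=E\circ(F_T\theta\otimes\iota)\circ\mathrm{AW}.
\]
In $\partial H_T+H_T\partial$, the terms in which the boundary falls on the second factor cancel, because $B_T\theta$ has degree one. The remaining terms are given by \eqref{eq:box}. Since $E\circ(e\otimes\iota)\circ\mathrm{AW}=\iota$, we obtain \eqref{eq:homotopy}.

Every cube $q$ in $F_T\tau$, or in $B_T\tau$ but not in $B_{T-1}\tau$, has a vertex $(\tau,m)$ with $|m|=T$. If $(\tau,m')$ is any vertex of $q$ and $v$ is a vertex of $\sigma$, then \eqref{eq:lip} gives
\[
d\bigl(s_\tau^{m'}x_v,\,s_\tau^mx_\sigma\bigr)\le d(x_v,x_\sigma)+\ell_1+\dots+\ell_r\le D_0 .
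\]
This proves the last assertion.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:small}}

Order the $\Lambda$-orbits of vertices of the triangulation. Listing the vertices of each simplex in increasing order identifies $C_*(\widetilde Y)$ with a subcomplex of $O_*$.

\subsubsection*{The cochain map $\Phi_T$}

Balls in $X$ are contractible. Hence a reduced simplicial cycle contained in a ball bounds in the union of the closed simplices meeting that ball. Since $\Lambda$ acts freely, induction on the degree gives an equivariant chain map
\[
\rho:R_*\to C_*(\widetilde Y)
\]
that sends each point to a vertex of a simplex containing it, and sends a tuple $(x_0,\dots,x_k)$ of diameter $D$ to a chain within distance $(k+1)(D+b)$ of $x_0$. The same induction gives an equivariant homotopy $h$ with
\[
\partial h+h\partial=\Id-\rho\iota
\]
such that $h\sigma$ lies within distance $C$ of $\sigma$. Define
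\[
\delta_T\alpha=\alpha\circ(h+\rho H_T),\qquad \Phi_T\alpha=\alpha\circ\rho\Psi_T .
\]
By \eqref{eq:homotopy}, in degrees at most $r-1$,
\begin{equation}\label{eq:Phi}
\boxed{\Phi_T=\Id-d\delta_T-\delta_Td .}
\end{equation}
The chain $(h+\rho H_T)\sigma$ lies within distance $CT$ of $\sigma$. Thus there is $C_T$, depending only on $G$, $b$ and $T$, such that for every direction field
\begin{equation}\label{eq:delta}
|\delta_T\alpha|\le C_T|\alpha| .
\end{equation}

\subsubsection*{Estimate for $\Phi_T$}

Let $\alpha$ be finitely supported. Let $U\subset\Lambda\backslash V$ be the set of points within distance $D_1$ of its support, where $D_1=D_0+r(2D_0+b)$. Then $\vol(U^+)\le C|\alpha|$. If $(\Phi_T\alpha)(\sigma)\ne0$, Proposition~\ref{prop:homotopy} and the bound on $\rho$ show that $N_T^U(\sigma)\ge1$.

Choose the direction field by applying Lemma~\ref{lem:select} to $Z_\sigma=N_T^U(\sigma)$. Proposition~\ref{prop:front} and the inequality $|Y|\le C\vol(\Lambda\backslash V)$ give
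\[
|\Phi_T\alpha|\le\sum_{\sigma\in\Sigma}N_T^U(\sigma)^2
\le C_0^2\sum_{\sigma\in\Sigma}\bigl(\mathbb E\,N_T^U(\sigma)\bigr)^2
\le C_1T^{2r-2}\Bigl(e^{-2cT}+\frac{|\alpha|}{|Y|}\Bigr)|\alpha| ,
\]
where $C_1$ depends only on $G$ and $b$. Fix $T$ with $C_1T^{2r-2}e^{-2cT}\le1/4$, and put $\varepsilon=(4C_1T^{2r-2})^{-1}$. For the chosen field we then have
\[
\boxed{|\Phi_T\alpha|\le\tfrac12|\alpha|\qquad\text{if }|\alpha|\le\varepsilon|Y| .}
\]

\subsubsection*{Iteration}

Let $\alpha_0=\alpha$ be a cocycle as in the theorem. Given $\alpha_i$, choose a direction field for it as above, and put $\alpha_{i+1}=\Phi_T\alpha_i$ and $\beta_i=\delta_T\alpha_i$. By \eqref{eq:Phi}, $\alpha_{i+1}=\alpha_i-d\beta_i$ is again a cocycle. Since $|\alpha_i|\le2^{-i}|\alpha|$, the sequence reaches zero. Hence $\alpha=d\beta$ with $\beta=\sum_i\beta_i$, and \eqref{eq:delta} gives $|\beta|\le2C_T|\alpha|$.

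Statement (1) and the first half of (2) follow at once. For the second half, suppose first that $|d\gamma|\le\varepsilon|Y|$. Then $d\gamma=d\beta$ with $|\beta|\le C|d\gamma|$, and $\gamma-\beta$ is a cocycle. Otherwise $|\gamma|\le|Y|\le\varepsilon^{-1}|d\gamma|$, and the zero cocycle suffices. This proves Theorem~\ref{thm:small}.

\subsection{Proof of Theorem~\ref{thm:gap}(1)}

Put $\eta=\varepsilon/2$. We may assume $j\le n$, so that $k=n-j$ satisfies $0\le k\le r-1$. Let $\mathcal O$ be the orientation module. Poincar\'e duality \cite{Sp} states that cap product with the fundamental class is an isomorphism
\[
H^j(M;A)\longrightarrow H_k^{\mathrm{lf}}(M;A\otimes\mathcal O)
\]
onto locally finite homology. Suppose that $u\in H^j(M;A)$ vanishes on $M_{<2\eta}$. We show that its dual class is zero.

Choose a smooth triangulation of $M$ whose simplices have lifts of diameter less than $\eta/10$, and order its vertices. It need not be a bounded triangulation. Represent $u$ by a simplicial cocycle vanishing on all simplices contained in $M_{<2\eta}$. The cap product of this cocycle with the fundamental cycle is a locally finite $k$-cycle $z$, carried by the $n$-simplices not contained in $M_{<2\eta}$. Displacement functions are $2$-Lipschitz, so these simplices form a subcomplex $L$ disjoint from $M_{<\eta}$.

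Choose a maximal $\eta/10$-separated subset of $M\setminus M_{<\eta}$, and let $\mathcal V\subset X$ be its preimage. Let $\widetilde Y$ be the complex whose simplices are the subsets of $\mathcal V$ of diameter less than $\eta$, with $x_v=v$. The set $\mathcal V$ is $\eta/10$-separated, and distinct points of one orbit in it are at least $\eta$ apart. Thus $\widetilde Y$ is a bounded complex. Give it a direction field as in Lemma~\ref{lem:proper}.

Move the vertices of the preimage of $L$ equivariantly to points of $\mathcal V$ at distance at most $\eta/10$. This sends simplices to ordered faces, with finitely many simplices going to each. It therefore sends $z$ to a locally finite cycle $z'$, a formal sum of orbits of ordered faces with coefficients in $A\otimes\mathcal O$.

Let $\str$ assign to a tuple of points of $X$ the singular simplex obtained by iterated geodesic coning. It is an equivariant chain map on $R_*$, and $\str(\mathbf x)$ lies in every ball containing the entries of $\mathbf x$. Moving the vertices and straightening defines a map $L\to M$. The geodesic homotopy from the inclusion to this map has tracks of bounded length, so it is proper. Hence $z$ and $\str(\iota z')$ define the same locally finite class.

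Now consider
\[
w=\sum_{T\ge1}\str\bigl((H_T-H_{T-1})z'\bigr).
\]
Given a compact subset of $M$, apply Lemma~\ref{lem:proper} to its closed $D_0$-neighborhood. By Proposition~\ref{prop:homotopy}, there are only finitely many pairs $(\sigma,T)$, with $\sigma\in\Sigma$, for which a simplex of $\str((H_T-H_{T-1})\sigma)$ or of $\str(\Psi_T\sigma)$ has image meeting the given set. It follows that $w$ is a locally finite chain, and that $\str(\Psi_Tz')$ leaves every compact set as $T\to\infty$.

Since $\partial z'=0$, identity \eqref{eq:homotopy} reads
\[
\partial\str(H_Tz')=\str(\iota z')-\str(\Psi_Tz').
\]
Letting $T\to\infty$ gives $\partial w=\str(\iota z')$. Thus $[z]=0$, and so $u=0$.

\subsection{Proof of Theorem~\ref{thm:gap}(2)}

It remains to treat the thin part. Since $\Lambda$ is torsion-free, we may replace $G$ by its adjoint group. Write $g=g_eg_hg_u$ for the Jordan decomposition into commuting elliptic, hyperbolic and unipotent parts. Let $\Min(g_h)$ be the set on which the displacement of $g_h$ is least. We record two facts before completing the proof.

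\begin{lemma}\label{lem:codim}
If $g$ has positive translation length, then $\Min(g_h)$ is a complete connected totally geodesic submanifold of dimension at most $n-r$.
\end{lemma}

\begin{proof}
If $g_h=1$, the Jacobson--Morozov theorem in the centralizer of $g_e$ gives conjugates of $g$ converging to $g_e$. As $g_e$ fixes a point, $g$ would have translation length zero. Hence, after conjugation, $g_h=\exp Z$ with $Z\ne0$ in the Lie algebra of the maximal split torus. The set $\Min(g_h)$ is the union of the geodesics parallel to $\exp(\mathbb RZ)o$. It is totally geodesic, and its codimension is the number of positive restricted roots $\alpha$ with $\alpha(Z)\ne0$, counted with multiplicity.

Let $W$ be the span of these roots. Suppose a root $\beta$ with $\beta(Z)=0$ is not orthogonal to one of them, say $\alpha$. The reflection of $\alpha$ in $\beta$ is again nonzero on $Z$, so $\beta\in W$. Every root thus lies in $W$ or in $W^\perp$. The root system is irreducible, so $\dim W=r$, and the codimension is at least $r$.
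\end{proof}

\begin{lemma}\label{lem:commute}
If $g_1,\dots,g_p$ generate a virtually nilpotent group, then the sets $\Min((g_i)_h)$ have a common point.
\end{lemma}

\begin{proof}
The identity component of the Zariski closure of this group is nilpotent, so its semisimple elements commute \cite[Theorem 10.6]{Bo}. For some $t\ge1$ it contains all the $g_i^t$, and hence their semisimple parts. In the adjoint representation, $(g_i)_h$ is a polynomial in the semisimple part of $g_i^t$. The elements $(g_i)_h$ therefore commute.

Each of them preserves the minimal sets of the others. If a semisimple isometry preserves a nonempty closed convex set, then its minimal set meets that set \cite[Proposition II.6.2]{BH}. The lemma follows by induction on $p$.
\end{proof}

By the Margulis lemma \cite{BGS}, there is $\varepsilon>0$ such that the elements of $\Lambda$ moving any given point less than $\varepsilon$ generate a virtually nilpotent group. Let $\mathcal P$ be the poset of nonempty finite intersections of the sets $\Min(\lambda_h)$, with $\lambda\in\Lambda\setminus\{1\}$, and let $|\mathcal P|$ be its order complex.

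The sets $\{x:d(x,\lambda x)<\varepsilon\}$, for $\lambda\ne1$, form a locally finite open cover of $X_{<\varepsilon}$. Normalizing the functions $\max(\varepsilon-d(x,\lambda x),0)$ gives an equivariant map from $X_{<\varepsilon}$ to the nerve of this cover. By Lemma~\ref{lem:commute}, the rule
\[
\{\lambda_0,\dots,\lambda_p\}\longmapsto\bigcap_i\Min((\lambda_i)_h)
\]
is an equivariant order-reversing map from the simplices of the nerve to $\mathcal P$. We obtain an equivariant map $X_{<\varepsilon}\to|\mathcal P|$. Consequently the restriction map in part (1) factors through equivariant cohomology:
\[
H^j(M;A)=H^j(\Lambda;A)\longrightarrow H^j_\Lambda(|\mathcal P|;A)\longrightarrow H^j(M_{<\varepsilon};A).
\]

The middle group is the limit of a spectral sequence \cite[Section VII.7]{Br}. Its term $E_1^{pq}$ is the product of the groups $H^q(\Lambda';A)$, where $\Lambda'$ runs over the stabilizers of representatives of the orbits of chains $P_0\subsetneq\dots\subsetneq P_p$ in $\mathcal P$.

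Each $P_i$ is a complete connected totally geodesic submanifold, so the dimensions increase strictly along the chain. Lemma~\ref{lem:codim} gives $\dim P_0\le n-r-p$. The group $\Lambda'$ acts freely and properly on the contractible manifold $P_0$. Hence $E_1^{pq}=0$ for $p+q>n-r$.

For $j>n-r$ the restriction map is therefore zero, and by part (1) it is injective. Thus $H^j(\Lambda;A)=0$ for every module $A$, that is,
\[
\boxed{\cd\Lambda\le n-r .}
\]
This proves Theorem~\ref{thm:gap}.

\section{Sharpness of the Bounds in Examples}\label{s:examples}

The first two examples attain the bound of Theorem~\ref{thm:gap}, so it cannot be improved as a function of $n$ and $r$. We do not claim that it is attained in every simple group. The last two examples concern the hypotheses.

\begin{example}[Special linear groups]\label{ex:sl}
Let $G=\mathrm{SL}_l(\mathbb R)$ with $l\ge3$, so that $n=l(l+1)/2-1$ and $r=l-1$. Let $\Lambda$ be the product of a torsion-free cocompact lattice in $\mathrm{SL}_{l-1}(\mathbb R)$ with the cyclic group generated by $\operatorname{diag}(2,\dots,2,2^{1-l})$. It acts freely and cocompactly on a totally geodesic submanifold of dimension $l(l-1)/2$. Projection onto this submanifold does not increase displacements, so $M$ has positive injectivity radius. The group is not Zariski dense and hence has infinite covolume. Here
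\[
\cd\Lambda=l(l-1)/2=n-r .
\]
\end{example}

\begin{example}[Orthogonal groups]
Let $G=\mathrm{SO}_0(p,q)$ with $2\le p\le q$ and $p+q\ge5$, so that $n=pq$ and $r=p$. A torsion-free cocompact lattice in $\mathrm{SO}_0(p,q-1)$ satisfies the hypotheses for the same reasons. Its cohomological dimension is $p(q-1)=n-r$.
\end{example}

\begin{example}[A cusp group]
The group $\mathrm{SL}_3(\mathbb R)$ contains torsion-free arithmetic lattices of $\mathbb Q$-rank one, defined by isotropic Hermitian forms over real quadratic fields. A cusp group of such a lattice has infinite covolume and is the fundamental group of a closed aspherical $4$-manifold, whereas $n-r=3$. It contains unipotent elements. Thus the hypothesis of Theorem~\ref{thm:gap}(2) cannot be omitted. In agreement with part (1), its top cohomology class is detected arbitrarily deep in the cusp.
\end{example}

\begin{example}[The degree $r$]
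In case (N), take $\Lambda=\{1\}$. The integral cochain equal to $1$ on one $r$-simplex and to $0$ on the others is a cocycle of size one. It pairs nontrivially with the fundamental cycle of an apartment containing that simplex, so it has no finitely supported primitive. Likewise, in Example~\ref{ex:sl},
\[
H_c^r(M;\mathbb F_2)\cong H_{n-r}(\Lambda;\mathbb F_2)\ne0 .
\]
Hence the main assertion of Theorem~\ref{thm:small} does not extend to degree $r$ in either case.
\end{example}

\begin{thebibliography}{99}

\bibitem{AB} P. Abramenko and K. S. Brown, \emph{Buildings: Theory and Applications}, Springer, 2008.

\bibitem{BBBS} Saar Bader, Shaked Bader, U. Bader and R. Sauer, Fixed point properties and cohomology of Banach representations of arithmetic groups, arXiv:2609.24951.

\bibitem{BS} U. Bader and R. Sauer, Higher property T and below-rank phenomena of lattices, arXiv:2511.20192.

\bibitem{BGS} W. Ballmann, M. Gromov and V. Schroeder, \emph{Manifolds of Nonpositive Curvature}, Birkh\"auser, 1985.

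\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's Property (T)}, Cambridge University Press, 2008.

\bibitem{Bo} A. Borel, \emph{Linear Algebraic Groups}, 2nd ed., Springer, 1991.

\bibitem{Bow} B. H. Bowditch, Bilipschitz triangulations of Riemannian manifolds, preprint, 2020.

\bibitem{BH} M. R. Bridson and A. Haefliger, \emph{Metric Spaces of Non-Positive Curvature}, Springer, 1999.

\bibitem{Br} K. S. Brown, \emph{Cohomology of Groups}, Springer, 1982.

\bibitem{CMW23} C. Connell, D. B. McReynolds and S. Wang, The natural flow and the critical exponent, preprint, 2023.

\bibitem{CMW25} C. Connell, D. B. McReynolds and S. Wang, Homological dimension of discrete subgroups in higher rank simple Lie groups, preprint, 2025.

\bibitem{Co} M. Cowling, Sur les coefficients des repr\'esentations unitaires des groupes de Lie simples, Lecture Notes in Math. 739, Springer, 1979, 132--178.

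\bibitem{DD} Y. Dikstein and I. Dinur, Coboundary and cosystolic expansion without dependence on dimension or degree, \emph{APPROX/RANDOM}, 2024.

\bibitem{EK} S. Evra and T. Kaufman, Bounded degree cosystolic expanders of every dimension, \emph{Proc. 48th ACM STOC}, 2016, 36--48.

\bibitem{FL24} M. Fr\k{a}czyk and B. Lowe, Minimal submanifolds, higher expanders, and waists of locally symmetric spaces, preprint, 2024.

\bibitem{FL26} M. Fr\k{a}czyk and B. Lowe, Minimal submanifolds and waists of locally symmetric spaces, arXiv:2609.40200.

\bibitem{GT} L. Gohla and A. Thom, High-dimensional expansion and soficity of groups, arXiv:2403.09582.

\bibitem{Gr} M. Gromov, Singularities, expanders and topology of maps. Part 2, \emph{Geom. Funct. Anal.} 20 (2010), 416--526.

\bibitem{HM} R. Howe and C. C. Moore, Asymptotic properties of unitary representations, \emph{J. Funct. Anal.} 32 (1979), 72--96.

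\bibitem{KL} M.-H. Kang and W.-C. W. Li, Artin $L$-functions on finite quotients of $\mathrm{PGL}_3$, \emph{Int. Math. Res. Not.} 2015, no.~19, 9251--9276.

\bibitem{KW} M.-H. Kang and C.-J. Wang, Combinatorial zeta functions of type $\widetilde A_2$, arXiv:2611.28064.

\bibitem{KY} M.-H. Kang and J.-K. Yu, Zeta functions of $\mathrm{PGL}_n$ over non-Archimedean local fields, arXiv:2607.21262.

\bibitem{Ka} M. Kapovich, Homological dimension and critical exponent of Kleinian groups, \emph{Geom. Funct. Anal.} 18 (2009), 2017--2054.

\bibitem{KKL} T. Kaufman, D. Kazhdan and A. Lubotzky, Isoperimetric inequalities for Ramanujan complexes and topological expanders, \emph{Geom. Funct. Anal.} 26 (2016), 250--287.

\bibitem{LY} E. Leuzinger and R. Young, Filling functions of arithmetic groups, \emph{Ann. of Math.} 193 (2021), 733--792.

\bibitem{LMM} A. Lubotzky, R. Meshulam and S. Mozes, Expansion of building-like complexes, \emph{Groups Geom. Dyn.} 10 (2016), 155--175.

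\bibitem{Oh} H. Oh, Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants, \emph{Duke Math. J.} 113 (2002), 133--192.

\bibitem{Sp} E. Spanier, Singular homology and cohomology with local coefficients and duality for manifolds, \emph{Pacific J. Math.} 160 (1993), 165--200.

\bibitem{Ti} J. Tits, Reductive groups over local fields, Proc. Sympos. Pure Math. 33, Part 1, Amer. Math. Soc., 1979, 29--69.

\end{thebibliography}

\end{document}
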